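\documentclass[11pt]{article}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newcommand{\opt}{\textrm{\sc OPT}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1:}}

\begin{document}
\title{Nonclairvoyant Scheduling on Related Machines\\ without Resource Augmentation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Shortest-Remaining-Processing-Time (SRPT) is $O(\log n)$-competitive for the total flow time of $n$ jobs on identical machines, and no online algorithm does better. This guarantee assumes that job sizes are known and that all machines are alike. When both assumptions are dropped, the published guarantees rely on giving the algorithm faster machines than the adversary.

We show that no extra speed is needed. We give a randomized algorithm that does not know job sizes and is $O(\log n)$-competitive for total flow time on any number of machines with arbitrary speeds. This is optimal, even among algorithms that know the sizes. We obtain the same optimal ratio for flow time plus energy on heterogeneous speed-scalable processors with arbitrary power functions.
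\end{abstract}

\section{Introduction}

A scheduler rarely knows how long its jobs are, and its machines are rarely all the same. We consider $m$ \emph{related} machines with speeds $s_1\ge\dots\ge s_m$, and $n$ jobs that arrive over time. Job $j$ is released at time $r_j$ and needs $p_j$ units of work. Jobs may be preempted and migrated, but a job cannot use two machines at once. If job $j$ completes at time $C_j$, its \emph{flow time} is $C_j-r_j$, and the goal is to minimize the total flow time. An online algorithm is \emph{nonclairvoyant} if it learns $p_j$ only when job $j$ completes.

The problem is well understood when sizes are known and machines are identical. Leonardi and Raz \cite{LR} showed that SRPT is $O(\log\min\{n/m,P\})$-competitive, where $P$ is the ratio of the largest size to the smallest. They gave a matching lower bound for randomized algorithms on $m\ge2$ machines. Fox and Moseley \cite{FM} showed that SRPT is \emph{scalable}: on machines that are $1+\epsilon$ times faster than the adversary's, it is $O(1/\epsilon)$-competitive.

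Less is known once either assumption is removed. For unknown sizes on identical machines, Becchetti and Leonardi \cite{BL} proved that the Randomized Multilevel Feedback algorithm (RMLF) of Kalyanasundaram and Pruhs \cite{KP03} is $O(\log n\cdot\log\min\{n/m,P\})$-competitive. Recent work still cites this as the best bound \cite{GKLSY}. For known sizes on related machines, Garg and Kumar \cite{GK} gave an $O(\log^2P)$-competitive algorithm. For unknown sizes on related machines, scalable algorithms exist \cite{GIKMP,IKMP}, but we know of no published polylogarithmic bound without extra speed. We determine the optimal ratio in this setting.

\begin{theorem}\label{thm:flow}
There is a randomized nonclairvoyant algorithm that is $O(\log n)$-competitive for total flow time on related machines. The constant does not depend on the number of machines or on their speeds.
\end{theorem}

The $\Omega(\log n)$ bound of \cite{LR} for two identical machines shows that this is optimal. Thus, in the worst case as a function of $n$, unknown sizes and unequal speeds together cost only a constant factor over SRPT. The adversary is oblivious, and machines may be time-shared, as in Round Robin. The algorithm knows the speeds but not $n$. Like RMLF, it knows a positive lower bound on the job sizes. The ratio does not depend on how loose that bound is.

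Speeds also differ because processors trade speed against power. In the model of \cite{BCP,GKP}, each processor has its own power function, and the objective is total flow time plus total energy. Nonclairvoyant algorithms are known for polynomial power functions on one processor \cite{CELLMP}, and for general ones with extra speed \cite{GIKMP}. Our method handles the general case with no extra speed.

\begin{theorem}\label{thm:energy}
There is a randomized nonclairvoyant algorithm that is $O(\log n)$-competitive for flow time plus energy on heterogeneous processors with arbitrary power functions. This is optimal.
\end{theorem}

Our starting point is the estimate behind the analyses of SRPT \cite{LR,FM}: on jobs of size at most $p$, SRPT lags the optimum by at most $mp$ units of work. RMLF has a similar lag on jobs that it has run for time about $p$. However, its random thresholds only ensure that such jobs typically have $p/\log n$ work left, so the lag can be spread over $m\log n$ jobs. We shrink the lag by promoting all jobs of a priority level once that level has left enough capacity unused. Promoted jobs may be nearly finished. We serve them by a last-in-first-out rule with random admission, under which nearly finished jobs do not pile up.

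Unequal speeds cause the main difficulty. We can no longer lose an additive $m$ at each level, since the number of machines that matter varies with time and depends on the unknown optimal schedule. We replace $m$ by the number of machines that have recently done a fixed amount of work, and we show that this number can be charged to the optimum. Sometimes many more jobs than this must be promoted. We then promote them at a random time and in a random order, so that a constant fraction of those still waiting are far from finished.

\medskip\noindent{\bf Related Work:} On one machine, Motwani, Phillips and Torng \cite{MPT} proved lower bounds of $\Omega(n^{1/3})$ for deterministic and $\Omega(\log n)$ for randomized nonclairvoyant algorithms. RMLF matches the latter \cite{BL}. Speed augmentation is due to Kalyanasundaram and Pruhs \cite{KP00}. Our levels and random thresholds are taken from RMLF \cite{KP03,BL}. Comparing remaining work level by level, starting from the last time a level had spare capacity, follows \cite{LR,BL}. Setting the power equal to the number of unfinished jobs, as we do in Section~\ref{sec:energy}, follows \cite{BCP,GKP}.

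\section{Preliminaries}

Number the jobs in order of release and assume $n\ge2$. Choose units so that $s_1=1$ and every $p_j\ge1$. Put $s_h=0$ for $h>m$, and let $\sigma(h)=s_1+\dots+s_h$ and $S=\sum_jp_j$. Let $e_j(t)$ be the work our algorithm has done on job $j$ by time $t$. We write $A\lesssim A'$ if $A\le cA'$ for an absolute constant $c$.

A \emph{reference schedule} is a schedule together with an integer function $k(t)$ such that, at each time $t$, at most $k(t)$ jobs are alive and the total processing rate is at most $\sigma(k(t))$. Fix one, let $O(t)$ be its set of alive jobs, and let $\opt=\int k(t)\,dt$. Since $\sigma(k)\le k$, we have $S\le\opt$. We prove the following statement. Theorem~\ref{thm:flow} is the case of an optimal schedule with $k(t)=|O(t)|$.

\begin{theorem}\label{thm:main}
For any finite or infinite nonincreasing sequence of speeds, the algorithm below has expected total flow time $O(\log n)\cdot\opt$. When it has $N$ unfinished jobs, it uses machines $1,\dots,N$.
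\end{theorem}

Let $B$ be the set of times at which a single work-conserving machine of speed $1$ would be busy. This set is deterministic and has measure $S$. Our algorithm keeps machine $1$ busy whenever it has a job, so it has jobs only at times in $B$. Let $B'$ be obtained by extending each component of $B$ to the right, to four times its length.

\subsection{The Algorithm}

The algorithm uses the constant $\eta=1/256$ and an integer constant $\beta\ge6$ that is fixed after Lemma~\ref{lem:ring}. All random choices are independent.

\step{Levels} Each unfinished job is in a level $i\ge0$. Let $\delta_i=2^i$. Let $a_i(t)$ be the number of jobs in levels $0,\dots,i$, with $a_{-1}=0$. The jobs of level $i$ run on machines $a_{i-1}+1,\dots,a_i$.

Let $\lambda_j=\lceil2\log_2(j+1)\rceil$ and $\Lambda=\lambda_n$. Job $j$ has thresholds $\theta_{0j}=0$ and
\[
\theta_{ij}=\delta_i\bigl(3\lambda_j-\min\{G_{ij},\lambda_j\}\bigr)\quad(i\ge1),
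\]
where $G_{ij}$ is an integer with $\Pr[G_{ij}\ge g]=2^{-g}$ for $g=0,1,\dots$. Thus $\theta_{i+1,j}\ge\theta_{ij}+2\delta_i$. A new job enters level $0$. An unfinished job in level $i$ moves to level $i+1$ when $e_j$ reaches $\theta_{i+1,j}$.

Level $i$ may also be \emph{flushed}. Its jobs then form a \emph{batch}, which is put in uniformly random order and moved to level $i+1$. A job in level $i$ is \emph{lifted} if $e_j<\theta_{ij}$, and \emph{queued} otherwise. The \emph{order} of a level lists first the lifted jobs, by batch and by position in the batch, and then the queued jobs, by index. A \emph{period} of a level is a maximal interval during which the level is nonempty and is not flushed.

\step{Lanes} Each level $i\ge1$ has imaginary machines called \emph{lanes}, numbered $1,2,\dots$. When $a_{i-1}=a$, each lane $\ell>2a+2$ \emph{owns} machine $a+\ell$. Lanes $1,\dots,2a+2$ own machines $a+1,\dots,3a+2$ in cyclic order, and the $2a+2$ cyclic shifts share time equally. The speed of a lane is the average speed of the machine it owns. Its \emph{capacity} over an interval is the integral of its speed. Lane speeds are nonincreasing in $\ell$, and lane $\ell$ only owns machines $h\ge\ell/2$.

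A copy of the $\ell$th job of a batch enters lane $\ell$. The size of the copy is the work the job needs to complete or to become queued, whichever is less. The copy is \emph{marked} with probability $1/2$. When a marked copy enters a lane, it and all earlier copies in that lane become \emph{eligible}. The lane always works on its last eligible unfinished copy. A copy progresses only through the work of its lane, whatever happens to the real job.

\step{Assigning Machines} For each cyclic shift, go through the machines of level $i$ from fastest to slowest. Suppose the lane that owns the current machine is working on the copy of a job that is still lifted in level $i$ and has no machine yet. Then that job gets the machine. Otherwise the machine goes to the first job in the order that has no machine yet, which we call a \emph{filler}.

A lifted job therefore progresses at least as fast as its copy. So for a job of the current period, the size of the copy is revealed no later than the lane finishes it. Copies from earlier periods have lower priority and can be ignored. Hence the algorithm is nonclairvoyant.

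\step{When to Flush} During a period of level $i$, a machine is \emph{warm} once it has done $\eta\delta_i$ work on levels $0,\dots,i$ in that period. Until then it is \emph{cold}. The warm machines are $1,\dots,q$ for some $q\ge0$. The level is \emph{ready} at time $t$ if lane $a_i(t)$ of level $i+1$ has had capacity at least $\delta_i$ in the period so far. There are two rules.
\begin{enumerate}
\item Flush if the level is ready and $a_i\le\beta(q+1)$.
\item Flush when a timer \emph{rings}. Each period has timers $c=0,1,\dots$. Timer $c$ runs whenever $s_{3a_i+2}>2^{-c-1}$ and it is not blocked. It rings when its running time reaches a target drawn uniformly from $[2\cdot2^c\delta_i,\,3\cdot2^c\delta_i]$. A batch of size $X$ that enters level $i$ \emph{blocks} timer $c$ for the next $\eta\delta_i\min\{1/s_{\lceil X/2\rceil},\,2^{c+1}\}$ time units.
\end{enumerate}

Simultaneous events are handled from the lowest level up. At level $i$, jobs that complete or move up leave first, and the period ends if the level is now empty. Next the flush rules are tested. Here $a_i$ counts the jobs about to enter the level, but a flush moves only the jobs already in it. Finally the entering jobs are admitted. With probability one, a ring coincides with no other event.

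No level depends on the state of a higher level. In particular, the speeds and inputs of the lanes of level $i$ do not depend on the marks or timers of level $i$.

\subsection{Periods}

In this subsection we fix a period of level $i$ and write $\delta=\delta_i$ and $a=a_i$.

\begin{lemma}\label{lem:spacing}
If the period ends with a batch of size $X$, then each of the lanes $1,\dots,X$ of level $i+1$ has capacity at least $\delta$ during the period. Hence the period lasts at least $\delta/s_{\lceil X/2\rceil}$.
\end{lemma}
\begin{proof}
Under Rule 1 the first claim follows from $X\le a$. Under Rule 2, let $c$ be the timer that rings, and let $a'\ge X$ be the value of $a$ at the ring. The timer ran for time at least $2^{c+1}\delta$. Whenever it ran, each lane $\ell\le a'$ owned a machine of index at most $3\max\{a,a'\}+2$, whose speed exceeds $2^{-c-1}$. The second claim holds because lane $X$ has speed at most $s_{\lceil X/2\rceil}$.
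\end{proof}

\begin{lemma}\label{lem:age}
While machine $h$ is cold, the age of the period is at most $4\delta/s_{3h}$.
\end{lemma}
\begin{proof}
We may assume $s_{3h}>0$. Choose $c$ with $2^{-c-1}<s_{3h}\le2^{-c}$, and let $D$ be the age. As $h$ is cold, the time spent with $a\ge h$ is at most $2^{c+1}\eta\delta$. At all other times timer $c$ runs unless it is blocked, and it has run for at most $3\cdot2^c\delta$.

Batches that entered before the period block the timer for at most $2^{c+1}\eta\delta$ in total, and so does the first batch that enters during the period. By Lemma~\ref{lem:spacing}, each later batch blocks it for at most $2\eta$ times the length of the period of level $i-1$ that produced the batch. Those periods are disjoint and lie inside ours. Thus $D\le(3+6\eta)2^c\delta+2\eta D$, which gives $D\le4\cdot2^c\delta\le4\delta/s_{3h}$.
\end{proof}

From now on $y$ ranges over $1,2,4,\dots$, and $M_y$ is the group of machines $\{y+1,\dots,2y\}$. The \emph{leak} of a group is the part of its capacity that is not used by levels $0,\dots,i$. Machine $1$ has no leak during a period.

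\begin{lemma}\label{lem:leak}
The leak of $M_y$ during the period is at most $17y\delta$.
\end{lemma}
\begin{proof}
The group leaks only when $a<2y$. If the level is ready at such a time, then $\beta(q+1)<a<2y$ by Rule 1, so $3(q+1)\le y$. By Lemma~\ref{lem:age}, all such times lie in the first $4\delta/s_y$ time units of the period. They contribute at most $4y\delta$.

Now consider the times when the level is not ready. Let $\rho_x$ be the speed of lane $x$ of level $i+1$. At each such time with $a\le x$, lane $x$ has had capacity less than $\delta$. So the integral of $\rho_x$ over these times is at most $\delta$.

If $a\le y/4$, take $x=y/4$. Then $\rho_x\ge s_{3x+2}\ge s_{y+1}$, and the group leaks at rate at most $y\rho_x$. Otherwise $x/2<a\le x$ for some $x\in\{y/2,y,2y\}$, and $\rho_x$ is the average of $s_{a+1},\dots,s_{3a+2}$. The group then leaks at rate at most
\[
\sigma(2y)-\sigma(a)\le\max\{2a+2,\,2y-a\}\,\rho_x\le4y\rho_x .
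\]
These four choices of $x$ contribute at most $13y\delta$ together.
\end{proof}

\section{Total Flow Time}

Total flow time is the integral of the number of unfinished jobs. We bound this number level by level, in three steps.
\begin{itemize}
\item The remaining work in a level and the number of warm machines can both be charged to $\opt$.
\item Apart from terms proportional to the number of warm machines, most jobs in a level can be charged to jobs with much work left.
\item The exception is a large batch that has just arrived. We bound the total cost of these batches separately.
\end{itemize}
Throughout, $\delta=\delta_i$, and $T$ is a time at which no event occurs, or the moment just before a ring.

\step{Remaining Work} Put $f_{i+1}=T$. For $l=i,i-1,\dots,0$, let $f_l$ be the start of the period of level $l$ that is in progress just before $f_{l+1}$. If level $l$ is empty just before $f_{l+1}$, let $f_l=f_{l+1}$. Let $J$ be the set of jobs released in $[f_0,T]$.

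Every job that is in level $l$ at some time in $[f_l,T]$ belongs to $J$. Indeed, such a job entered level $l$ at a time $t\ge f_l$. If $l=0$, it was released then. If $l>0$, it was in level $l-1$ just before $t$. In that case $t>f_{l-1}$, since $t=f_l$ forces $f_{l-1}<f_l$, and induction applies.

For $t\in[f_l,f_{l+1})$ put $a(t)=a_l(t)$, and say that the work done at time $t$ on machines $1,\dots,a(t)$ is \emph{counted}. All counted work is on jobs of $J$. Let $w_j$ be the counted work on job $j$, and let $W_y$ be the counted work of $M_y$. Define
\[
\Phi=\frac1\delta\sum_{j\in J\setminus O(T)}(p_j-w_j),\qquad
U=1+\frac1\delta\sum_y\min\{W_y,y\delta\},\qquad V_i(T)=\Phi+U .
\]
Two facts are immediate.
\begin{itemize}
\item[(V1)] If $x$ machines have each done $\eta\delta/2$ work on levels $0,\dots,i$ in the current period, then $V_i(T)\ge\eta x/2$. In particular $q+1\lesssim V_i(T)$.
\item[(V2)] At most $k(T)+256V_i(T)$ jobs $j\in J$ have $p_j-w_j\ge\delta/256$. This includes every job in levels $0,\dots,i$ with at least $\delta/256$ work left.
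\end{itemize}

\begin{lemma}\label{lem:volume}
For every outcome of the random choices and every finite set $I$ of levels,
\[
\sum_{i\in I}\int_{B'}V_i(T)\,dT\lesssim(|I|+\Lambda)\,\opt .
\]
\end{lemma}
\begin{proof}
Let $D=T-f_0$, let $c_y=\sigma(2y)-\sigma(y)$, and let $\tau_y$ be the amount of time in $[f_0,T]$ with $k>y$. Machine $1$ does counted work throughout $[f_0,T]$. Summing Lemma~\ref{lem:leak} over $l\le i$ gives
\begin{equation}\label{eq:leak}
c_yD-W_y\le34y\delta .
\end{equation}
The reference schedule completes $J\setminus O(T)$ within $[f_0,T]$, where it does at most $D+\sum_yc_y\tau_y$ work. The counted work totals $D+\sum_yW_y$. Therefore
\begin{equation}\label{eq:balance}
\delta\Phi\le\sum_y(c_y\tau_y-W_y)+\sum_{j\in J\cap O(T)}w_j .
\end{equation}

We first bound the sum over $y$. For $t\le T$, let $\tau(t)$ be the amount of time in $[t,T]$ with $k>y$. Define
\[
\Gamma_y(T)=\sup\bigl\{\min\{35y,\;c_y\tau(t)/\delta\}\;:\;t\le T,\ \ c_y(T-t)\le2c_y\tau(t)+34y\delta\bigr\}.
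\]
We claim that
\begin{equation}\label{eq:gamma}
c_y\tau_y-W_y+\tfrac12\min\{W_y,y\delta\}\le\delta\,\Gamma_y(T).
\end{equation}
If $W_y\ge2c_y\tau_y$, the left side is nonpositive. Otherwise \eqref{eq:leak} shows that $t=f_0$ is allowed in the supremum. The left side is at most $c_y\tau_y$, and by \eqref{eq:leak} it is also at most $35y\delta$. This proves the claim.

Next we integrate $\Gamma_y$. Assume $c_y>0$, since otherwise $\Gamma_y=0$. Let $K_y=\{t:k(t)>y\}$ and $\omega=y\delta/c_y$. If an allowed $t$ has $\tau(t)\ge\omega$, then $K_y$ has density at least $1/36$ in $[t,T]$. By the Hardy--Littlewood maximal inequality, such times $T$ have measure $\lesssim|K_y|$, and at these times $\Gamma_y\le35y$. At all other times, every allowed $t$ has $T-t\le36\omega$, so $\Gamma_y(T)\le(y/\omega)\,|K_y\cap[T-36\omega,T]|$. Hence $\int\Gamma_y\lesssim y|K_y|$, and $\Gamma=\sum_y\Gamma_y$ satisfies $\int\Gamma\lesssim\opt$.

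We turn to the last sum in \eqref{eq:balance}. Call a job of $J$ \emph{long} if $e_j(T)>4000\Lambda\delta$. Every job has $w_j\le\theta_{i+1,j}\le6\Lambda\delta$. Let $Y$ be the largest $y$ with
\[
s_{y+1}\cdot|\{t\in[f_0,T]:a(t)>y/2\}|\ge\delta,
\]
or $0$ if there is none. If $Y>0$, machines $1,\dots,\lfloor Y/2\rfloor+1$ each do at least $\delta$ counted work. So $Y\le2U$ in all cases.

A group $M_y$ with $y>Y$ gives any one job of $J$ at most $35\delta$ work. The times with $a(t)>y/2$ contribute at most $\delta$. At the other times $y\ge2$ and $M_{y/2}$ does no counted work, although its total speed is at least $ys_{y+1}/2$. By \eqref{eq:leak}, these times contribute at most $34\delta$.

Only groups with $y<n$ are ever used, and there are at most $\Lambda$ of them. So each long job receives more than $3959\Lambda\delta$ uncounted work from the groups with $y\le Y$. By \eqref{eq:leak}, these groups do at most $68Y\delta\le136U\delta$ uncounted work. The long jobs therefore satisfy
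\[
\sum w_j\le6\Lambda\delta\cdot\frac{136U}{3959\Lambda}\le\frac{U\delta}4 .
\]

Let $\Psi_i(T)$ be the sum of $e_j(T)/\delta_i$ over the jobs $j\in O(T)$ with $e_j(T)\le4000\Lambda\delta_i$. From \eqref{eq:balance} and \eqref{eq:gamma} we get $\Phi+(U-1)/2\le\Gamma+\Psi_i+U/4$, so $V_i\le2+4\Gamma+4\Psi_i$. For each job, its terms in $\sum_i\Psi_i$ form a geometric series, so $\sum_i\Psi_i(T)\le8000\Lambda k(T)$. Integrating and using $|B'|\le4S\le4\,\opt$ proves the lemma.
\end{proof}

\step{Counting Jobs} Call job $j$ a \emph{candidate} for level $i$ if $p_j>\theta_{ij}$, and a \emph{strong candidate} if $p_j\ge\theta_{ij}+\delta$. Every queued job is a candidate. Among the jobs released by time $T$, take the maximum over all suffixes, including the empty one, of
\[
\#\text{candidates}-3\cdot\#\text{strong candidates},
\]
and call it $Z^Q_i(T)$.

We claim that $\E Z_i^Q(T)\lesssim1$. For $i=0$ every job is a strong candidate, so $Z^Q_0=0$. For $i\ge1$, let $x_j$ and $x'_j$ indicate that $j$ is a candidate and a strong candidate. There is an integer $g$ such that $x_j=1$ exactly when $\min\{G_{ij},\lambda_j\}\ge g$, and $x_j'=1$ whenever this minimum is at least $g+1$. Hence $\E x_j\le2\E x'_j+2^{-\lambda_j}$, and
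\[
\E(3/2)^{x_j-3x'_j}=1+\tfrac12\E(x_j-x'_j)-\tfrac59\E x'_j\le1+2^{-\lambda_j}.
\]
The jobs are independent and $\sum_j2^{-\lambda_j}\le1$. Exposing them from last to first, the maximal inequality for nonnegative supermartingales gives $\Pr[Z^Q_i(T)\ge z]\le e\,(2/3)^z$.

For the lanes we use the following lemma, whose proof is in Section~\ref{sec:lane}.

\begin{lemma}\label{lem:lane}
Fixed jobs $1,\dots,K$ arrive in this order at a lane of speed $1$, at least one time unit apart. Fix a time $\tau$ no earlier than the last arrival. There is a random variable $Z\ge0$, depending only on the marks, such that $\Pr[Z\ge z]\le ce^{-z/c}$ for an absolute constant $c$ and the following holds. In every suffix of the jobs, the number unfinished at time $\tau$ is at most $Z$ plus $60$ times the number with at least $1/16$ work left.
\end{lemma}

Condition on the speeds and inputs of the lanes of level $i$, and measure time in each lane by its capacity. By Lemma~\ref{lem:spacing}, Lemma~\ref{lem:lane} applies to each lane with unit $\delta_{i-1}$. At time $T$ it gives independent variables $Z_1,Z_2,\dots$. There are absolute constants $\gamma,c_1>0$ with $\E e^{\gamma(Z_\ell-c_1)}\le1$. So
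\[
Z_i^L(T)=\sup_{x\ge0}\sum_{\ell\le x}(Z_\ell-c_1)
\]
satisfies $\Pr[Z_i^L(T)\ge z]\le e^{-\gamma z}$. Put $Z_0^L=0$ and $Z_i=Z_i^Q+Z_i^L$. Then $\E Z_i(T)\lesssim1$ for every fixed $T$.

Now let $T$ lie in a period of level $i$. The number $q$ and the words warm and cold refer to time $T$. Call a job of the level \emph{large} if it has at least $\delta/64$ work left. Call it \emph{young} if it entered the level less than $\eta\delta/s_{q+1}$ time units ago. Let $j^Q$ be the largest index of a job that ran on a warm machine while queued in this period, or $0$ if there is none. Let $j^L$ be the last job, in the order of lifted jobs, that was a filler on a warm machine while lifted in this period, if there is one.

\begin{lemma}\label{lem:count}
At time $T$ the following hold.
\begin{enumerate}
\item[(a)] During the period, each job has received at most $\eta\delta$ work from cold machines while in levels $0,\dots,i$. At most $q$ jobs have stayed in these levels throughout the last $\eta\delta/s_{q+1}$ time units of the period. In particular, at most $q$ jobs of the level are not young.
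\item[(b)] For every $g$, the number of queued jobs with index above $g$ is at most $q+Z_i(T)$ plus three times the number of released strong candidates with index above $\max\{g,j^Q\}$.
\item[(c)] At most $q$ lifted jobs come no later than $j^L$. For every $x$, the number of lifted jobs with copies in lanes $1,\dots,x$ is at most $q+c_1x+Z_i(T)$ plus $60$ times the number of large jobs.
\end{enumerate}
\end{lemma}
\begin{proof}
Since machine $q+1$ is cold, $s_{q+1}$ times the time spent with $a_i>q$ is less than $\eta\delta$. This gives (a).

For (b), note that a queued job runs only as a filler. When $j^Q$ ran on a warm machine, every job of smaller index in levels $0,\dots,i$ had a faster machine. All jobs of smaller index had been released by then, and jobs never move down. So at most $q$ jobs in level $i$ at time $T$ have index at most $j^Q$. The other queued jobs are candidates, and we apply the definition of $Z_i^Q$.

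The first claim of (c) follows in the same way, because every job that precedes $j^L$ entered the level no later than $j^L$ did. The jobs of this period that come after $j^L$ form a suffix of each lane's input. While lifted, such a job can gain on its copy only as a filler on a cold machine, so it gains at most $\eta\delta$. If the job is still lifted, its copy is unfinished. If its copy has at least $\delta_{i-1}/16=\delta/32$ work left, then the job is still lifted and is large. Apply Lemma~\ref{lem:lane} to lanes $1,\dots,x$ and use $\sum_{\ell\le x}Z_\ell\le c_1x+Z_i^L(T)$.
\end{proof}

\step{Batches} Let $R_i(T)$ be $Z_i(T)$ plus the number of strong candidates for level $i$ that are in levels below $i$ at time $T$. The function $R_i$ does not depend on the timers of level $i$. Each of these strong candidates has at least $\delta_i$ work left. So by (V2),
\begin{equation}\label{eq:R}
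R_i\lesssim Z_i+k+V_{i-1},\qquad\text{where }V_{-1}=0 .
\end{equation}

\begin{lemma}\label{lem:ring}
There is an absolute integer $C\ge2$, independent of $\beta$, with the following property. Suppose a timer of level $i$ rings at time $T$, producing a batch of size $X>2(q+1)$ with $X'$ large jobs. Then $X\le C\,(X'+q+1+R_i(T))$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:spacing}, the period has lasted at least $\delta/s_{q+1}$. By Lemma~\ref{lem:count}(a), at most $q$ jobs of the batch were released before it began.

Apply Lemma~\ref{lem:count}(b) with $g$ the last job released before the period. A strong candidate with index above $\max\{g,j^Q\}$ has received at most $\eta\delta$ work while queued in level $i$. So it is either in a lower level or is a large job of level $i$. This bounds the queued jobs.

Let $c$ be the timer that rings. Then $s_{q+1}\ge s_{3a_i+2}>2^{-c-1}$. A young job from an incoming batch of size above $2(q+1)$ would mean that timer $c$ is blocked. So every young lifted job has its copy in lanes $1,\dots,2(q+1)$. Parts (a) and (c) of Lemma~\ref{lem:count} now bound the lifted jobs.
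\end{proof}

We fix $\beta=4C$. Consider a batch of size $X$ that leaves level $i$ at time $T$, when $q$ machines are warm. We give it a \emph{defect} according to its type.
\begin{itemize}
\item It is \emph{small} if $X\le\beta(q+1)$, and its defect is $X$. Every other batch comes from a ring.
\item It is \emph{bad} if it is not small and $X\le4CR_i(T)$, and its defect is $X$.
\item Otherwise it is \emph{good}. By Lemma~\ref{lem:ring}, at least $X/(2C)$ of its jobs are large. Its defect is the largest $z$ such that its last $z$ positions hold fewer than $z/(4C)$ large jobs, or $0$ if there is no such $z$.
\end{itemize}
By Chernoff's bound for sampling without replacement \cite{H}, a given $z$ has this property with probability at most $e^{-z/(16C)}$. So given the history up to the flush, the expected defect of a good batch is $O(1)$.

If $X\ge2\beta$, the \emph{grace interval} of the batch is $[T,\,T+\eta\delta_{i+1}/s_{\lfloor X/2\beta\rfloor}]$. Otherwise it is empty. The \emph{cost} of a batch is its defect times the length of its grace interval. Let $F_{i+1}(t)$ be the total defect of the batches from level $i$ whose grace intervals contain $t$, and let $F_0=0$.

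\begin{lemma}\label{lem:level}
The number of jobs in level $i$ at time $T$ is $\lesssim V_i(T)+k(T)+Z_i(T)+F_i(T)$.
\end{lemma}
\begin{proof}
We may assume the level is nonempty. Recall that $q+1\lesssim V_i(T)$. Apply Lemma~\ref{lem:count}(b) with $g$ the last job released before $f_0$. Work in level $i$ is counted only during the current period. So a strong candidate $j\in J$ with $j>j^Q$ has $w_j\le\theta_{ij}+\eta\delta$, and thus $p_j-w_j\ge\delta/2$. By (V2), this bounds the queued jobs.

Put $x=2\beta(q+1)$. Lemma~\ref{lem:count}(a,c) and (V2) bound the lifted jobs that are not young, and those with copies in lanes $1,\dots,x$. Any other lifted job is young and belongs to a batch of size above $x$. By Lemma~\ref{lem:spacing}, two such batches arrive at least $\delta/(2s_{q+1})$ apart, so only one is involved. Its grace interval contains $T$. If it is small or bad, its size is at most $F_i(T)$ and we are done.

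Suppose it is good. If a queued job has run on a warm machine since the batch arrived, then fewer than $q$ jobs were lifted at that moment, and we are done. Otherwise consider the $z$ jobs of the batch that come after $j^L$ and after position $2q$. Their lanes never own a warm machine, so they have run only on cold machines since they arrived. Those that were large in level $i-1$ are still in level $i$, with at least $\delta_{i-1}/64-\eta\delta=\delta/256$ work left. Either $z\le F_i(T)$ or there are at least $z/(4C)$ such jobs, in which case (V2) bounds $z$. At most $3q$ other jobs of the batch are still lifted.
\end{proof}

\begin{lemma}\label{lem:cost}
We have $\E\int F_{i+1}\lesssim\opt+\E\int_{B'}(V_i+V_{i-1})$.
\end{lemma}
\begin{proof}
The left side is the expected total cost of the batches that leave level $i$. Only batches with $X\ge2\beta$ have a cost.

A small batch of this kind has $1\le\lfloor X/2\beta\rfloor\le q$, so its cost is $\lesssim q\delta/s_q$. During the period that produced it, machine $q$ took time at least $\eta\delta/(2s_q)$ to do the second half of the work that made it warm. Throughout that time $V_i\ge\eta q/2$ by (V1). So the small batches cost $\lesssim\int_BV_i$ in total.

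By Lemma~\ref{lem:spacing}, the grace interval of a batch is no longer than the period that produced it. These periods are disjoint and lie in $B$. So the expected cost of the good batches is $\lesssim S$.

Now suppose timer $c$ produces a bad batch at time $T$. Choose $y$ with $y\le X<2y$. Then $y\le4CR_i(T)$ and $s_{2y}\ge s_{3a_i+2}>2^{-c-1}$. The cost of the batch is therefore at most
\[
g_c(T)=\sum_{y\,\le\,4CR_i(T),\ \ s_{2y}>2^{-c-1}}\frac{2y\delta}{s_{2y}} .
\]
Since $q+1\le a_i$, we also have $s_{3(q+1)}>2^{-c-1}$. By Lemma~\ref{lem:age}, if the period began at time $f$, then $T$ lies in the \emph{window} $[f+2\cdot2^c\delta,\;f+8\cdot2^c\delta]$.

Fix $c$ and the sequence number of the period. Condition on all random choices except the target of timer $c$ in this period and the timers of later periods of level $i$. This determines $g_c$ and $f$, and whether the period survives until its window begins. It also determines the run of level $i$ for as long as timer $c$ does not ring. The target is uniform in an interval of length $2^c\delta$, and the timer runs at rate at most $1$. So the ring time has density at most $1/(2^c\delta)$. The expected cost is thus at most $(2^c\delta)^{-1}$ times the integral of $g_c$ over the window, and it is zero if the period does not survive until then.

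Periods that survive begin at least $2\cdot2^c\delta$ apart. So each time lies in at most four of their windows, and these windows lie in $B'$. The expected cost of all bad batches is therefore at most
\[
4\,\E\int_{B'}\sum_c\frac{g_c(t)}{2^c\delta}\,dt
=4\,\E\int_{B'}\ \sum_{\substack{y\le4CR_i(t)\\ s_{2y}>0}}\frac{2y}{s_{2y}}\sum_{c:\,2^{-c}<2s_{2y}}2^{-c}\,dt
\;\lesssim\;\E\int_{B'}R_i(t)\,dt .
\]
The lemma follows from \eqref{eq:R} and $\E Z_i(t)\lesssim1$.
\end{proof}

\medskip\noindent{\bf Final Analysis:} A period that ends in a flush of level $i$ lasts at least $\delta_i$ and lies in $B$, so $\delta_i\le S$. A job that enters level $i\ge1$ by reaching its threshold has size above $\delta_i$. Hence the levels with $\delta_i>2S$ are always empty.

Let $i_0$ be the largest $i$ with $\delta_i\le S/(n^2\Lambda)$, or $0$ if there is none. A job receives at most $3\Lambda\delta_{i_0}$ work in the levels below $i_0$, and machine $1$ works on these levels whenever they hold a job. So they hold jobs for total time at most $3n\Lambda\delta_{i_0}$. They contribute at most $3S$ to the flow time.

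There remain $O(\log n)$ levels. Integrate Lemma~\ref{lem:level} over $B$ for each of them, take expectations, and apply Lemma~\ref{lem:cost}. Let $I$ consist of these levels and the at most two levels directly below $i_0$. By Lemma~\ref{lem:volume}, the expected total flow time is
\[
\lesssim|I|\cdot\opt+\E\sum_{i\in I}\int_{B'}V_i\;\lesssim\;(|I|+\Lambda)\,\opt=O(\log n)\cdot\opt .
\]
This proves Theorem~\ref{thm:main}, and with it Theorem~\ref{thm:flow}.\qed

\section{Flow Time Plus Energy}\label{sec:energy}

There are $m$ processors. Processor $g$ runs at speed $Q_g(x)$ when it draws power $x$. The function $Q_g$ is nondecreasing and concave, with $Q_g(0)=0$. As in \cite{BCP}, concavity loses no generality, because a processor can alternate between settings. Speeds may be bounded or unbounded. A job runs on one processor at a time.

For each processor $g$ and each integer $x\ge1$, create a virtual machine of speed $Q_g(x)-Q_g(x-1)$. Merge these $m$ nonincreasing lists greedily into one sequence $s_1\ge s_2\ge\cdots$. The first $h$ virtual machines consist of a prefix of each list, and
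\[
\sigma(h)=\max\Bigl\{\sum_gQ_g(x_g)\;:\;x_g\in\mathbb Z_{\ge0},\ \sum_gx_g=h\Bigr\}.
\]
Run the algorithm of Theorem~\ref{thm:main} on the virtual machines. With $N$ unfinished jobs it uses the first $N$ of them, of which some number $x_g$ belong to processor $g$. Run processor $g$ at power $x_g$, and share it among the jobs on those $x_g$ virtual machines in proportion to their speeds. Every job gets its virtual rate. The total power is $N$, so the energy used equals the total flow time.

Now take any schedule on the real processors. At time $t$, suppose it has $N^*$ alive jobs and its busy processors draw powers $x_g$. At most $N^*$ processors are busy. Put $k(t)=\max\{N^*,\sum_g\lceil x_g\rceil\}$, summing over the busy processors. The total speed is at most $\sigma(k(t))$, so this is a reference schedule. Also $k(t)\le N^*+\sum_gx_g$, so $\int k$ is at most its flow time plus energy.

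\medskip\noindent{\bf Final Analysis:} Theorem~\ref{thm:main} now gives the upper bound in Theorem~\ref{thm:energy}. For the lower bound, take two processors with $Q_g(x)=\min\{x,1\}$. These act as identical unit-speed machines. A schedule that is optimal for flow time needs energy $S$, which is at most its flow time. So the $\Omega(\log n)$ bound of \cite{LR} carries over with the loss of a factor of two.\qed

\section{Proof of Lemma~\ref{lem:lane}}\label{sec:lane}

Let $t_g$ be the arrival time of job $g$, and let $S_g$ be the total size of jobs $1,\dots,g$. Regard index $0$ as marked, and let $g^*$ be the last marked index. The $n_0$ jobs after $g^*$ are not eligible, and $\Pr[n_0\ge z]\le2^{-z}$.

Two consecutive marked indices $g<g'$ delimit a \emph{block} $(g,g']$, whose jobs become eligible at time $t_{g'}$. The \emph{value} of the block is $S_g-t_{g'}$.

Picture the eligible work as a stack that rests on an endless dummy job, with work removed from the top at rate $1$. If $g$ is the last marked job to have arrived by time $t$, we may take the top of the stack to be at height $S_g-t$. Each block is then placed with its bottom at a height equal to its value. At time $\tau$, what remains of a block is the part below the lowest height that the top has reached since the block was placed. That height is the minimum of $S_{g^*}-\tau$ and the values of all later blocks.

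So scan the blocks from last to first, keeping a running minimum of their values that starts at $S_{g^*}-\tau$. A block has work left exactly when it lowers the minimum, and its remaining work is the amount by which it does so. Call such blocks \emph{live}, and number them $1,2,\dots$ in the order of the scan. Let $n_r$ be the number of unfinished jobs in live block $r$, or $0$ if there is no such block.

Suppose live block $r$ exists and its left delimiter is $b$. For $r=0$, put $b=g^*$. Condition on the marks of $b,\dots,K$, and let $\mu$ be the current minimum. The marks before $b$ are still independent and uniform.

\begin{lemma}\label{lem:step}
Under this conditioning, $\Pr[n_{r+1}>z]\le2^{-z}$ for every integer $z\ge0$. With probability at least $1/5$, either live block $r+2$ does not exist, or live blocks $r+1$ and $r+2$ together have at least one unit of work left.
\end{lemma}
\begin{proof}
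Whether job $g$ is unfinished depends only on the marks of $g,\dots,K$. Reveal marks backward from $b$ until the first unfinished job $g\le b$ is found. The other unfinished jobs of its block are exactly $g-1,g-2,\dots$, down to but excluding the next marked index. This proves the first claim.

Let $A$ be the event that live block $r+2$ exists. Let $A'$ be the event that live block $r+1$ or $r+2$ exists and has value at most $\mu-1$. We show that $\Pr[A]\le4\Pr[A']$.

Take an outcome in $A$, and let $(g,g']$ be live block $r+2$. Then $1\le g'<b$. Unmark $g'$, and mark $g'+1$ if it is not already marked. This changes only marks before $b$. The new block $(g,g'+1]$ has value at least $1$ below that of $(g,g']$, since $t_{g'+1}\ge t_{g'}+1$. In particular its value is at most $\mu-1$.

The block that began after $g'$ either disappears or loses its first job, which raises its value. All later blocks are unchanged. So $(g,g'+1]$ is live, and no block to its right has become live. It is therefore live block $r+1$ or $r+2$, and the new outcome lies in $A'$. The old outcome can be recovered from the new one by specifying which of these two blocks was modified and whether $g'+1$ was marked. So the map is at most four-to-one, and $\Pr[A]\le4\Pr[A']$.

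The event in the lemma contains both $A'$ and the complement of $A$. Its probability is at least $\max\{\Pr[A]/4,\,1-\Pr[A]\}\ge1/5$.
\end{proof}

Group the live blocks in pairs. For $u\ge1$, let $\nu_u=n_{2u-1}+n_{2u}$. Let $\xi_u=1$ if live block $2u$ does not exist or the pair contains a job with at least $1/16$ work left, and let $\xi_u=0$ otherwise.

Condition on the earlier pairs. By Lemma~\ref{lem:step}, $\Pr[\nu_u>16]\le2\cdot2^{-8}$. If at most $16$ jobs have a unit of work left between them, then one of them has at least $1/16$. Hence $\Pr[\xi_u=1]\ge1/5-2^{-7}\ge1/6$. With $\alpha=1.03$, the same lemma gives $\E\alpha^{\nu_u}\le(\alpha/(2-\alpha))^2$. Since $\alpha^{\nu_u}\ge1$,
\[
\E\,\alpha^{\nu_u-60\xi_u}\le\Bigl(\frac{\alpha}{2-\alpha}\Bigr)^2-\frac{1-\alpha^{-60}}6<1 .
\]
So $Z'=\sup_{v\ge0}\sum_{u\le v}(\nu_u-60\xi_u)$ satisfies $\Pr[Z'\ge z]\le\alpha^{-z}$.

Finally, take any suffix of the jobs. If it contains no unfinished job of a live block, it has at most $n_0$ unfinished jobs. Otherwise let $v$ be the largest index of a pair in which it has an unfinished job. The suffix contains pairs $1,\dots,v-1$ entirely, and both blocks of each of these pairs exist. So it has at least $\sum_{u<v}\xi_u$ jobs with at least $1/16$ work left. Its number of unfinished jobs is at most
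\[
n_0+\sum_{u\le v}\nu_u\le n_0+Z'+60+60\sum_{u<v}\xi_u .
\]
Thus $Z=n_0+Z'+60$ has the required properties.\qed

\section{Conclusion}

The optimal randomized competitive ratio for nonclairvoyant total flow time on related machines is $\Theta(\log n)$, and the same holds for flow time plus energy on heterogeneous processors. These bounds are tight in the worst case over machine speeds. Particular speed profiles allow better ratios, and it would be interesting to determine the optimal ratio for each profile. We have not tried to optimize constants, and we do not know how to remove the known lower bound on job sizes. It is also open whether $O(\log n)$ is achievable for parallelizable jobs that share a concave speedup curve. There, lower levels can no longer be served independently of higher ones, and our analysis depends on that independence.

\begin{thebibliography}{99}
\bibitem{BCP} N.~Bansal, H.-L.~Chan, and K.~Pruhs. Speed scaling with an arbitrary power function. \emph{ACM Trans. Algorithms}, 9(2), 2013.
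\bibitem{BL} L.~Becchetti and S.~Leonardi. Nonclairvoyant scheduling to minimize the total flow time on single and parallel machines. \emph{J. ACM}, 51(4), 2004.
\bibitem{CELLMP} H.-L.~Chan, J.~Edmonds, T.-W.~Lam, L.-K.~Lee, A.~Marchetti-Spaccamela, and K.~Pruhs. Nonclairvoyant speed scaling for flow and energy. \emph{Algorithmica}, 61(3), 2011.
\bibitem{FM} K.~Fox and B.~Moseley. Online scheduling on identical machines using SRPT. In \emph{SODA}, 2011. arXiv:1011.2187.
\bibitem{GK} N.~Garg and A.~Kumar. Better algorithms for minimizing average flow-time on related machines. In \emph{ICALP}, 2006.
\bibitem{GIKMP} A.~Gupta, S.~Im, R.~Krishnaswamy, B.~Moseley, and K.~Pruhs. Scheduling heterogeneous processors isn't as easy as you think. In \emph{SODA}, 2012.
\bibitem{GKLSY} A.~Gupta, H.~Kaplan, A.~Lindermayr, J.~Schl\"oter, and S.~Yingchareonthawornchai. Better late than never: Online flow time scheduling with online estimates. arXiv:2609.07402, 2026.
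\bibitem{GKP} A.~Gupta, R.~Krishnaswamy, and K.~Pruhs. Scalably scheduling power-heterogeneous processors. In \emph{ICALP}, 2010.
\bibitem{H} W.~Hoeffding. Probability inequalities for sums of bounded random variables. \emph{J. Amer. Statist. Assoc.}, 58, 1963.
\bibitem{IKMP} S.~Im, J.~Kulkarni, K.~Munagala, and K.~Pruhs. SelfishMigrate: A scalable algorithm for non-clairvoyantly scheduling heterogeneous processors. In \emph{FOCS}, 2014.
\bibitem{KP00} B.~Kalyanasundaram and K.~Pruhs. Speed is as powerful as clairvoyance. \emph{J. ACM}, 47(4), 2000.
\bibitem{KP03} B.~Kalyanasundaram and K.~Pruhs. Minimizing flow time nonclairvoyantly. \emph{J. ACM}, 50(4), 2003.
\bibitem{LR} S.~Leonardi and D.~Raz. Approximating total flow time on parallel machines. \emph{J. Comput. Syst. Sci.}, 73(6), 2007.
\bibitem{MPT} R.~Motwani, S.~Phillips, and E.~Torng. Nonclairvoyant scheduling. \emph{Theoret. Comput. Sci.}, 130(1), 1994.
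\end{thebibliography}

\end{document}
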